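\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Proj}{\mathbf{P}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TNS}{T_{\mathrm{NS}}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\SL}{SL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{Notations}{Notations}
\numberwithin{equation}{section}

\begin{document}

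\title[Multi-height analysis on varieties of Pl\"ucker type]{Multi-height analysis of rational points of varieties of Pl\"ucker type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Peyre's multi-height formula, and the Manin--Peyre conjecture with equidistribution, for every smooth, projective and split variety over $\Q$ whose Cox ring is obtained from the Pl\"ucker algebra of $\Gr(2,n)$ by replacing each coordinate with a squarefree monomial in its own variables and adjoining free variables. These varieties carry torus actions of arbitrary complexity.
\end{abstract}

\maketitle

\section{Introduction}

The conjectures of Batyrev, Franke, Manin, Tschinkel and Peyre \cite{FMT,BM,Pe1} predict the number of rational points of bounded anticanonical height on a variety which is close to being Fano. In \cite[Question 4.8]{Pe2}, Peyre asked for a finer formula, in which the heights attached to all line bundles are prescribed at once.

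For toric varieties the anticanonical count is due to Batyrev and Tschinkel \cite{BT}, and Salberger \cite{Sa} obtained it in the split case from the universal torsor. Bongiorno \cite{Bo1} proved the multi-height formula for split toric varieties over $\Q$, and recovered the anticanonical count from it in \cite{Bo2}. In that setting the torsor is open in an affine space. The next problem is to treat torsors which have equations, and in particular torus actions whose general orbits have positive codimension. This codimension is the \emph{complexity} of the action.

Blomer, Br\"udern, Derenthal and Gagliardi \cite{BBDG} used the circle method to treat many torsors given by one equation between monomials. The Pl\"ucker equations occur in de la Bret\`eche's work on the quintic del Pezzo surface \cite{dlB1} and the Segre cubic \cite{dlB2}. For the quintic surface, equidistribution is proved in \cite{BDW}, and the multi-height formula over function fields in \cite{BFG}. For varieties with a dense orbit we refer to \cite{Eq}.

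In this paper each Pl\"ucker coordinate of $\Gr(2,n)$ is replaced by a product of any number of variables. The resulting varieties have a torus action of complexity $n-3$ with rational quotient $M_{0,n}$. We prove the multi-height formula for all of them, in every interior direction, and then the Manin--Peyre conjecture. To our knowledge neither statement was known for this class. The difficulty appears for $n\geqslant5$. The torsor is then not a complete intersection, and one has to evaluate a correlation of $\binom n2$ restricted divisor functions at quadratic arguments. For instance, one threefold in Example \ref{ex} leads to five quartic equations in twenty variables, and the expected number of solutions in a cube is only the square root of its volume.

Our method is to regard the Pl\"ucker coordinates $\det(x_j,x_k)$ as the edges of a complete graph. We show that the kernel $f(\det(x,y))$ is quasi-random whenever $f$ has small Fourier coefficients, even in very lopsided boxes. The weights can then be replaced by their major arc parts one edge at a time. This combines the counting argument for quasi-random graphs \cite{CGW} with a simple case of the concatenation idea of Tao and Ziegler \cite{TZ}; compare Matthiesen's work \cite{Ma} on divisor functions at linear arguments. Near the boundary of the cone we use Hooley's $\Delta$-functions together with a Nair--Tenenbaum bound, a familiar combination in divisor problems. The method needs the monomials to be squarefree. Unlike \cite{Bo1}, we give no rate of convergence in the final statements.

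\textbf{Structure.} Section 2 defines the varieties and states the results. Section 3 turns them into a statement on the universal torsor. Section 4 contains the estimates for weighted sums over Pl\"ucker vectors. In Section 5 we count points on the torsor and conclude.

\section{Terminology and statement of the results}

\subsection{Heights and measures}

Let $V$ be a smooth, projective and geometrically integral variety over $\Q$. We assume that $V$ is \emph{split}, meaning that $\Pic(V)=\Pic(V_{\overline\Q})$ is free of finite rank $r$.

Choose line bundles forming a basis of $\Pic(V)$, and an adelic metric on each of them. Thus the norms are continuous, real valued, and given by a model at almost all places. Taking tensor products, we get a height $H_L$ for every $L\in\Pic(V)$. Any adelic metric on $\omega_V^{-1}$ arises in this way when this class is non-zero. The \emph{multi-height} $h:V(\Q)\to\Pic(V)^\vee_\R$ is given by $\langle L,h(P)\rangle=\log H_L(P)$.

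\begin{Notations}
We put $\kappa(v)=\langle\omega_V^{-1},v\rangle$ and $d\nu=e^{\kappa(v)}dv$, where $dv$ gives covolume one to $\Pic(V)^\vee$. If $C_{\mathrm{eff}}^\vee$ is the dual of the effective cone, then
\[
\alpha(V)=\frac1{(r-1)!}\int_{C_{\mathrm{eff}}^\vee}e^{-\kappa(v)}dv .
\]
The metric on $\omega_V^{-1}$ defines local measures $\mu_{V,\infty}$ and $\mu_{V,p}$ as in \cite{Pe1}. The Tamagawa measure on the adelic space $V(\Ad)$ is $\mu_V=\mu_{V,\infty}\prod_p(1-1/p)^r\mu_{V,p}$, and $\tau(V)$ is its total mass.
\end{Notations}

\subsection{Varieties of Pl\"ucker type}

Let $n\geqslant4$ and let $E$ be the set of two-element subsets of $\{1,\dots,n\}$. A $2\times n$ matrix $M$ with columns $x_1,\dots,x_n$ has minors $a_{jk}(M)=\det(x_j,x_k)$ for $j<k$. The vector $a(M)$ lies on the cone $C\subset\Aff^E$ defined by
\[
a_{ij}a_{kl}-a_{ik}a_{jl}+a_{il}a_{jk}=0\qquad(i<j<k<l).
\]
Let $R=R_0\sqcup\bigsqcup_{I\in E}R_I$ be a finite set, with $R_I\neq\varnothing$ for all $I\in E$. For $t\in\Aff^R$ we put
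\[
a_I(t)=\prod_{\rho\in R_I}t_\rho,\qquad Y=\{t\in\Aff^R\mid a(t)\in C\}.
\]
The variables indexed by $R_0$ are called \emph{free}. We write $Y^\circ\subset Y$ for the open subset where no coordinate vanishes.

\begin{definition}
A smooth, projective and split variety $V$ over $\Q$ is \emph{of Pl\"ucker type} if its Cox ring is isomorphic to some $\Q[Y]$, with every $t_\rho$ homogeneous. We denote by $D_\rho\in\Pic(V)$ the degree of $t_\rho$, and by $U\subset V$ the open subset where no $t_\rho$ vanishes.
\end{definition}

The classes $D_\rho$ are non-zero and generate the effective cone. The diagonal symmetries of $Y$ induce a torus action of complexity $n-3$ on $V$.

\begin{example}\label{ex}
When every $R_I$ has one element we get the intrinsic Grassmannians of type $(2,n)$ studied in \cite{QW}. They include $\Gr(2,n)$, the quotients $(\Proj^1)^n/\!/\mathrm{PGL}_2$ for odd $n$, and for $n\geqslant5$ the blow-up $S$ of $\Proj^{n-3}$ in $n-1$ general rational points.

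Suppose that $t_0$ is free, that $\rho\in R_I$, and that $\{t_0=t_\rho=0\}\subset V$ is smooth and non-empty. The ideal $(t_0,t_\rho)$ is prime and generated by a regular sequence. The Cox ring of the blow-up is therefore its extended Rees algebra (see \cite{HKL}), which is obtained by substituting $t_0=t_0't''$ and $t_\rho=t't''$. So the blow-up is again of Pl\"ucker type.

Start from $S\times\Proj^1$ and repeatedly blow up the divisors $a_I=0$ of the strict transform of $S\times\{0\}$. In this way the cardinalities $\sharp R_I$ can be prescribed freely. For $n=5$, blowing up each of the ten lines once gives a threefold of Picard rank $16$ with $a_I=t_It_I'$ for all $I$.
\end{example}

\subsection{The main theorems}

For $v\in\Pic(V)_\R^\vee$ we put $|v|=\max_\rho|\langle D_\rho,v\rangle|$. We say that $v$ is \emph{admissible} if $\langle D_\rho,v\rangle\geqslant|v|^{1/2}$ for all $\rho$.

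\begin{theorem}\label{thmA}
Let $V$ be of Pl\"ucker type. Let $\varphi$ be continuous on $V(\Ad)$, and let $\psi$ be continuous with compact support on $\Pic(V)_\R^\vee$. As $|v|\to\infty$ through admissible values,
\[
\sum_{P\in U(\Q)}\varphi(P)\,\psi(h(P)-v)=e^{\kappa(v)}\Bigl(\int\varphi\,d\mu_V\int\psi\,d\nu+o(1)\Bigr).
\]
In particular, if $\mathrm D$ is a finite union of compact polyhedra and $u$ is any point of the interior of $C_{\mathrm{eff}}^\vee$, then as $B\to\infty$
\[
\sharp\{P\in U(\Q)\mid h(P)\in\mathrm D+\log(B)u\}=\bigl(\nu(\mathrm D)\tau(V)+o(1)\bigr)B^{\langle\omega_V^{-1},u\rangle}.
\]
\end{theorem}

\begin{theorem}\label{thmB}
Let $V$ be of Pl\"ucker type. Then $\omega_V^{-1}$ is big, and
\[
\sharp\{P\in U(\Q)\mid H_{\omega_V^{-1}}(P)\leqslant B\}\sim\alpha(V)\tau(V)B(\log B)^{r-1}.
\]
These points become equidistributed in $V(\Ad)$ for the measure $\mu_V/\tau(V)$.
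\end{theorem}

\section{The universal torsor}

\subsection{Description of the torsor}

An element $s$ of the torus $\TNS$ dual to $\Pic(V)$ acts on $Y$ by multiplying $t_\rho$ by $s(D_\rho)$. In particular $e^v\in\TNS(\R)$ multiplies $t_\rho$ by $e^{\langle D_\rho,v\rangle}$.

Let $\cT\subset Y$ be the complement of the common zeros of the monomials of a fixed very ample degree. Then $\pi:\cT\to V$ is a universal torsor, and $Y\setminus\cT$ has codimension at least two \cite[\S1.6]{ADHL}. The same equations and monomials define models of $Y$ and $\cT$ over $\Z$.

We give $\SL_2$ the invariant form $dg=dx_1\,dx_2/d(\det)$, where $x_1,x_2$ are the columns. The matrices of rank two form an $\SL_2$-torsor over $C\setminus\{0\}$, so $\omega_C=dM/dg$ is a volume form on $C\setminus\{0\}$. On $Y^\circ$ we put $\omega=a^*\omega_C\wedge dt/da$.

\begin{lemma}\label{geom}
\begin{enumerate}
\item Over any field, $\cT$ contains the points of $Y$ with at most one zero coordinate, and $a(t)\neq0$ for $t\in\cT$.
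\item There are $\xi_1,\dots,\xi_n\in\Pic(V)_\Q$ such that $a_{jk}$ has degree $\xi_j+\xi_k$.
\item The form $\omega$ extends to a volume form on $\cT_\Q$, and
\[
\omega_V^{-1}=2\sum_j\xi_j+\sum_{\rho\in R_0}D_\rho=\frac2{n-1}\sum_{\rho\notin R_0}D_\rho+\sum_{\rho\in R_0}D_\rho .
\]
In particular $\omega_V^{-1}$ is big.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) No $t_\rho$ divides all the chosen monomials, since $Y_\Q\setminus\cT_\Q$ contains no divisor. This gives the first claim. The map $Y\to C$ is flat, $\cT_\Q$ is regular, and $C_\Q$ is singular at $0$. Hence $a\neq0$ on $\cT_\Q$. If $a(t)=0$ for a point of $\cT$ over some field, the vector of zeros and ones with the same support would be such a point over $\Q$.

(2) The torus $\TNS$ acts diagonally on $\Aff^E$ and preserves $C$. The quadrics containing $C$ are spanned by the Pl\"ucker trinomials, no two of which share a monomial. So each trinomial is homogeneous. It follows that $\xi_j=\frac12(\deg a_{jk}+\deg a_{jl}-\deg a_{kl})$ does not depend on $k$ and $l$.

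(3) On the locus where at most one coordinate vanishes, $a$ is smooth and non-zero, so $\omega$ is regular and non-vanishing. The complement of this locus has codimension two, because two distinct $a_I$ vanish together in codimension two on $C$. Thus $\omega$ extends to a volume form on $\cT_\Q$. The form $\omega_C$ has weight $2\sum\xi_j$, and $dt/da$ has weight $\sum_{R_0}D_\rho$. Contracting $\omega$ with a basis of the Lie algebra of $\TNS$ trivializes $\pi^*\omega_V$, so the weight of $\omega$ is $\omega_V^{-1}$.
\end{proof}

\subsection{Heights and measures on the torsor}

Let $\mu_\cT=|\omega|_\infty\prod_p|\omega|_p$ on $\cT(\Ad)$. No convergence factors are needed, because $\cT(\Z_p)$ has volume $1+O(p^{-2})$ by Lemmas \ref{geom}(1) and \ref{local}. The next lemma is the usual descent, as in \cite[\S5]{Sa} and \cite[\S4]{Pe2}.

\begin{lemma}\label{descent}
Given $\varphi$ and $\psi$ as in Theorem \ref{thmA}, there is $\Phi\in C_c(\cT(\Ad))$ such that $\int\Phi\,d\mu_\cT=\int\varphi\,d\mu_V\int\psi\,d\nu$ and, for all $v$,
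\[
\sum_{P\in U(\Q)}\varphi(P)\psi(h(P)-v)=\sum_{t\in Y^\circ(\Q)}\Phi(e^{-v}t).
\]
\end{lemma}

\begin{proof}
At each place, the local height of $t$ with respect to $L$ is $|f(t)|/\|f(\pi(t))\|$, where $f$ is any local generator of $L$. Summing the logarithms gives a continuous map $h_\cT:\cT(\Ad)\to\Pic(V)^\vee_\R$. It equals $h\circ\pi$ on rational points, and $h_\cT(e^vt)=h_\cT(t)+v$. The map
\[
(\pi,h_\cT):\cT(\Ad)/\TNS(\Q)\longrightarrow V(\Ad)\times\Pic(V)_\R^\vee
\]
is a principal bundle under the compact group $\TNS(\Ad)^1/\TNS(\Q)$. So the pull-back of $\varphi\otimes\psi$ has compact support, and is of the form $\sum_{s\in\TNS(\Q)}\Phi(st)$ with $\Phi\in C_c(\cT(\Ad))$. Since $U(\Q)=Y^\circ(\Q)/\TNS(\Q)$ by Hilbert's Theorem 90, the sums agree.

At each place, $|\omega|$ is the anticanonical local height times the product of the local measure on $V$ and the Haar measure on $\TNS$. This holds up to constants whose product is one. With the factors $(1-1/p)^{-r}$, which cancel those in $\mu_V$, the compact group above has volume one. Hence the integrals agree.
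\end{proof}

Both main theorems will follow from the next statement.

\begin{theorem}\label{thmT}
Let $\Phi\in C_c(\cT(\Ad))$ and $N_\Phi(v)=\sum_{t\in Y^\circ(\Q)}\Phi(e^{-v}t)$.
\begin{enumerate}
\item As $|v|\to\infty$ with $v$ admissible, $N_\Phi(v)=e^{\kappa(v)}\bigl(\int\Phi\,d\mu_\cT+o(1)\bigr)$.
\item For all $v$ and all $\eps>0$ we have $N_\Phi(v)\ll_{\Phi,\eps}e^{\kappa(v)}(1+|v|)^\eps$. Moreover $N_\Phi(v)=0$ unless $\langle D_\rho,v\rangle\geqslant-O_\Phi(1)$ for all $\rho$.
\end{enumerate}
\end{theorem}

\section{Weighted sums over Pl\"ucker vectors}

\begin{Notations}
We write $\ee(x)=e^{2\pi ix}$, and $\widehat f(\alpha)=\sum_af(a)\ee(-\alpha a)$ for $f\in\ell^2(\Z)$. The number of positive divisors of $a$ is $d(a)$. The \emph{content} of an integer vector is the gcd of its coordinates. The letter $\eps$ denotes an arbitrarily small positive number, which may change from line to line.

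Fix a smooth function $W\geqslant0$ with compact support in the set of real $2\times n$ matrices of rank two. Define $\chi$ on $C(\R)$ by $\chi(a(M))=\int_{\SL_2(\R)}W(gM)\,dg$. Implied constants may depend on $n$, $\eps$ and the fixed test functions. Let
\[
0<X_1\leqslant\dots\leqslant X_n,\qquad A_{jk}=X_jX_k,\qquad\bX=\prod_jX_j^2 .
\]
We assume that $1\leqslant A_I\leqslant B$ for all $I$, with $B\geqslant16$. Thus $X_2\geqslant1$, but $X_1$ may be very small. For functions $f_I$ on $\Z$ we put
\[
\Lambda(f)=\sum_{M}\chi\bigl((a_I(M)/A_I)_I\bigr)\prod_{I\in E}f_I(a_I(M)),
\]
where $M$ runs over the $\SL_2(\Z)$-orbits of integer matrices with $a_{12}(M)\neq0$. When the parameter $Z$ occurs, it satisfies
\begin{equation}\label{Zrange}
\exp\bigl((\log B)^{1/3}\bigr)\leqslant Z\leqslant A_{12},
\end{equation}
so that every power of $\log B$ is $O(Z^\eps)$.
\end{Notations}

\subsection{Unfolding}

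We proceed as in Siegel's mean value theorem. In each orbit, the matrices with $x_1=(m,0)$ and $m\geqslant1$ form one free orbit of the upper unipotent subgroup of $\SL_2(\Z)$. Modulo this subgroup write
\[
g=k_\vartheta\begin{pmatrix}y&y\theta\\0&1/y\end{pmatrix},\qquad dg=y\,dy\,d\vartheta\,d\theta,
\]
where $k_\vartheta$ is a rotation, $y>0$ and $0\leqslant\theta<1$. Then
\begin{equation}\label{unfold}
\Lambda(f)=\sum_{m\geqslant1}\int\sum_{\substack{x_2,\dots,x_n\in\Z^2\\a_{12}\neq0}}W\Bigl(\frac{gx_1}{X_1},\dots,\frac{gx_n}{X_n}\Bigr)\prod_If_I(a_I)\,dg .
\end{equation}
A non-zero term has $my\ll X_1$. It also has $y\gg1/X_2$, because the second coordinate of $x_2$ is non-zero. These conditions define a set $\Omega$ of pairs $(m,g)$, of measure $O(X_1^2)$.

Let $\lambda\ll1$ be the first minimum of $g\Z^2$. On $\Omega$ the second minimum is $O(y+1/y)=O(X_2)$, so $\lambda\gg1/X_2$. Choose a basis $b_1,b_2$ of $\Z^2$ of determinant one whose image under $g$ is reduced. Then
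\begin{equation}\label{box}
|g(ub_1+u'b_2)|\ll X\quad\Longrightarrow\quad u\ll X/\lambda,\quad u'\ll X\lambda .
\end{equation}
In particular, for $j\geqslant2$ the vector $x_j$ takes $O(X_j^2)$ values in \eqref{unfold}.

\begin{lemma}\label{skew}
For fixed $y$, the set of $\theta$ such that $|gx|<\eta$ for some $x\in\Z^2$ not proportional to $x_1$ has measure at most $2\eta^2$. For $L\geqslant1$, the pairs $(m,g)$ with $my\ll X_1$ and $\lambda<L/X_2$ have measure $O(X_1^2L^2/A_{12})$.
\end{lemma}

\begin{proof}
In the first statement there is an integer $1\leqslant z'\leqslant\eta y$ such that $\theta z'$ is within $\eta/y$ of an integer. Each $z'$ accounts for measure at most $2\eta/y$. Now take $\eta=L/X_2$. If $\lambda<\eta$, then either we are in this situation or $y<\eta$. The total measure is
\[
\ll X_1^2\eta^2+\sum_m\min(X_1/m,\eta)^2\ll X_1^2\eta^2+X_1\eta\ll X_1^2L^2/A_{12}.\qedhere
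\]
\end{proof}

\subsection{Weights with small Fourier coefficients}

The following bilinear estimate is the key point of the paper.

\begin{lemma}\label{bilinear}
Let $L,H,K\geqslant1$. Let $N_1,N_1',N_2,N_2'\geqslant L$ satisfy $N_1N_2'\asymp N_1'N_2\asymp A\geqslant1$ and $N_2'\ll N_2$. Let $f$ be supported on $|a|\ll A$, and let $|G_1|,|G_2|\leqslant1$. Then
\begin{multline*}
\sum_{\substack{|u|\leqslant N_1\\|u'|\leqslant N_1'}}\ \sum_{\substack{|w|\leqslant N_2\\|w'|\leqslant N_2'}}G_1(u,u')G_2(w,w')f(uw'-u'w)\\
\ll_K A^2\Bigl(\frac{H^2\|f\|_2^3\|\widehat f\|_\infty}{A^{5/2}}\Bigr)^{1/4}+A^2\|f\|_\infty(\log3A)^{O_K(1)}\bigl(L^{-1}+H^{-K}\bigr)^{1/4}.
\end{multline*}
\end{lemma}

\begin{proof}
The terms with $u'w'=0$ contribute $O(A^2\|f\|_\infty/L)$. Fix non-zero $u',w'$ and let $\Sigma(u',w')$ be the sum over $u$ and $w$. Apply Cauchy--Schwarz in $u$, extend $u$ to $\Z$, and apply Cauchy--Schwarz again. This gives
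\[
|\Sigma(u',w')|^4\ll N_1^2N_2^2\sum_{|w_1|,|w_2|\leqslant N_2}\Bigl|\sum_{u\in\Z}f(uw'-u'w_1)\overline{f(uw'-u'w_2)}\Bigr|^2 .
\]
The inner sum depends only on $h=u'(w_1-w_2)$ and on the class $c$ of $-u'w_1$ modulo $w'$. Each class arises from $O(\gcd(u',w')N_2/|w'|)$ values of $w_1$. Hence
\[
|\Sigma(u',w')|^4\ll N_1^2N_2^3\,\frac{\gcd(u',w')}{|w'|}\,\Xi(u',w'),
\]
where
\begin{gather*}
\Xi(u',w')=\sum_{u'\mid h}\ \sum_{c\bmod w'}\Bigl|\sum_{a\equiv c}f(a)\overline{f(a+h)}\Bigr|^2=\sum_{u'\mid h}\ \sum_{w'\mid h'}\Pi(h,h'),\\
\Pi(h,h')=\sum_af(a)\overline{f(a+h)}\,\overline{f(a+h')}f(a+h+h').
\end{gather*}
Sorting by the gcd gives $\sum_{u',w'}(\gcd(u',w')/|w'|)^{1/3}\ll N_1'N_2'^{\,2/3}$. By H\"older's inequality,
\begin{equation}\label{holder}
\Bigl(\sum_{u',w'}|\Sigma(u',w')|\Bigr)^4\ll A^5\sum_{u',w'}\Xi(u',w')=A^5\sum_{h,h'\ll A}d_1(h)d_2(h')\Pi(h,h'),
\end{equation}
where $d_i(h)$ counts the non-zero divisors of $h$ in $[-N_i',N_i']$.

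Let $d_i^*(h)=d_i(h)$ if $h\neq0$ and $d(h)\leqslant H$, and let $d_i^*(h)=0$ otherwise. We have $N_i'\ll A/L$, so the moments of the divisor function give
\[
\sum_{h\ll A}(d_i-d_i^*)(h)\ll A(\log3A)^{O_K(1)}(L^{-1}+H^{-K}),\qquad\sum_{h\ll A}d_i(h)\ll A\log3A .
\]
As $\Pi\ll A\|f\|_\infty^4$, replacing $d_i$ by $d_i^*$ in \eqref{holder} produces the second term of the lemma. For fixed $a$, Fourier inversion and Parseval's identity give
\[
\Bigl|\sum_{h,h'}d_1^*(h)\overline{f(a+h)}\;d_2^*(h')\overline{f(a+h')}\;f(a+h+h')\Bigr|\leqslant4H^2\|f\|_2^2\|\widehat f\|_\infty .
\]
Summing against $|f(a)|$ and using $\|f\|_1\ll A^{1/2}\|f\|_2$ gives the first term.
\end{proof}

\begin{prop}\label{uniform}
Let all the $f_J$ belong to $\ell^2(\Z)$, and let $I\in E$.
\begin{enumerate}
\item If $1\notin I$, then
\[
\Lambda(f)\ll\bX Z^\eps\biggl(\Bigl(\frac{\|f_I\|_2^3\|\widehat{f_I}\|_\infty}{A_I^{5/2}}\Bigr)^{1/4}+\frac{\|f_I\|_\infty}{Z^{1/12}}\biggr)\prod_{J\neq I}\|f_J\|_\infty .
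\]
\item If $I=\{1,j\}$, then
\[
\Lambda(f)\ll\bX Z^\eps\,\frac{\|\widehat{f_I}\|_\infty}{A_I}\prod_{J\ni j,\ J\neq I}\|\widehat{f_J}\|_1\prod_{J\not\ni j}\|f_J\|_\infty .
\]
\end{enumerate}
\end{prop}

\begin{proof}
We may multiply $f_I$ by $\varpi(a/A_I)$, where $\varpi$ is a smooth cutoff equal to $1$ on a large interval. The Fourier transform of this cutoff has $L^1$-norm $O(1)$, so the norms in the statement grow by bounded factors. We absorb the condition $a_{12}\neq0$ into $f_{12}$. This at most doubles $\|\widehat{f_{12}}\|_\infty$.

(1) Let $I=\{j,k\}$ and $L=Z^{1/3}$. By Lemma \ref{skew}, the pairs with $\lambda<L/X_2$ contribute $O(\bX Z^{-1/3}\prod\|f_J\|_\infty)$ to \eqref{unfold}. For the other pairs, fix all vectors except $x_j$ and $x_k$. Restrict these two to the boxes \eqref{box}, and separate the variables in $W$ by Fourier inversion. Every factor other than $f_I$ now depends on at most one of $x_j$ and $x_k$. We apply Lemma \ref{bilinear} with $H=Z^\eps$ and $K=1/\eps$, and sum trivially over the rest.

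(2) Fix $(m,g)\in\Omega$ and all vectors except $x_j=(z,z')$. Write each $f_J$ with $j\in J\neq I$ as the integral of its Fourier transform. Since $a_J$ is linear in $x_j$, we are left with sums
\[
\sum_{z,z'}W_0\Bigl(\frac{y(z+\theta z')}{X_j},\frac{z'}{yX_j}\Bigr)\ee(\alpha z+\alpha'z')f_I(mz'),
\]
where $W_0$ has uniformly bounded support and derivatives. Use Poisson summation in $z$ and Fourier inversion in the second argument of $W_0$. The modulus of the sum is at most
\[
\frac{X_j}y\sum_{b\in\Z}\int_\R\Bigl|\widehat{W_0}\Bigl(\frac{(b-\alpha)X_j}y,\zeta\Bigr)\Bigr|d\zeta\cdot\sup_{\gamma}\Bigl|\sum_{z'}f_I(mz')\ee(\gamma z')\Bigr|\ll\frac{X_j}y\|\widehat{f_I}\|_\infty .
\]
Here we used that $X_j/y\gg1$, and that the last sum is an average of $m$ values of $\widehat{f_I}$. Finally $m\ll A_{12}$ on $\Omega$, so $\int_\Omega X_j/y\ll X_1X_j\log B=X_1^2X_j^2(\log B)/A_I$.
\end{proof}

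\subsection{The major arcs}

Let $\Theta(\alpha)$ be the value of $\Lambda$ for $f_I(a)=\ee(\alpha_Ia)$. For $\gamma\in(\Q/\Z)^E$ of order $q$, let $S(\gamma)$ be the mean of $\ee(\gamma\cdot a(M))$ over matrices $M$ modulo $q$. For $\beta\in\R^E$, let $S_\infty(\beta)=\int W(M)\ee(\beta\cdot a(M))\,dM$.

\begin{prop}\label{major}
If $\alpha_I=\gamma_I+\beta_I/A_I$ and $\gamma$ has order $q$, then
\[
\Theta(\alpha)=\zeta(2)\bX S(\gamma)S_\infty(\beta)+O\bigl(\bX q(1+|\beta|)Z^{-1/3}\bigr).
\]
Moreover $|S(\gamma)|\leqslant q^{-2}$ and $S_\infty(\beta)\ll(1+|\beta|)^{-1}$.
\end{prop}

\begin{proof}
Put $L=Z^{1/3}$. We may assume that $q(1+|\beta|)\leqslant L$. By Lemma \ref{skew} we may discard the pairs with $\lambda<L/X_2$. For the others $y\geqslant L/X_2$, so $a_{12}=0$ holds for only $O(X_2^2/L)$ vectors $x_2$, and we may restore these.

For $j\geqslant2$, the lattice $qg\Z^2/X_j$ has a fundamental domain of diameter $O(q/L)$. We split $x_2,\dots,x_n$ into classes modulo $q$ and replace the sums by integrals, within the stated error. Then we restore the discarded pairs. Since $g\mapsto g(1,0)$ sends $dg$ to Lebesgue measure, the result is
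\[
\bX S_\infty(\beta)\sum_{m\geqslant1}m^{-2}S(\gamma;m),
\]
where $S(\gamma;m)$ is the mean with $x_1=(m,0)$ fixed.

By invariance under $\SL_2(\Z/q\Z)$, the mean for a fixed $x_1$ depends only on $\gcd(x_1,q)$. A divisor $c$ of $q$ divides a uniform $x_1$ with probability $c^{-2}$. It divides $m$ with the same probability for the law $m^{-2}/\zeta(2)$. So the sum over $m$ is $\zeta(2)S(\gamma)$.

If $u,w$ are the rows of $M$, then $\gamma\cdot a(M)=u\Gamma w^{\mathrm t}$, where $\Gamma$ is the alternating matrix with entries $\gamma_{jk}$. So $S(\gamma)$ is the probability that $u\Gamma=0$. If $p^i$ exactly divides $q$, some $\gamma_{jk}$ has order divisible by $p^i$. The equation then determines $u_j$ and $u_k$ modulo $p^i$ in terms of the other coordinates. Thus $S(\gamma)\leqslant q^{-2}$.

Similarly, with $\Gamma$ built from $\beta$, integration in $w$ gives $S_\infty(\beta)\ll\int_{|u|\ll1}(1+|u\Gamma|)^{-2}du$. Some coordinate of $u\Gamma$ has a coefficient $\gg|\beta|$, and the last bound follows.
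\end{proof}

\subsection{Upper bounds}

In this subsection we do not assume \eqref{Zrange}. Let $F\geqslant1$ be a function on the positive integers such that, for some $K$ and $\delta\geqslant0$,
\begin{equation}\label{class}
F(1)=1,\qquad F(ab)\leqslant d(a)^KF(b),\qquad\sum_{a\leqslant x}\frac{F(a)}a\ll(\log3x)^{1+\delta}.
\end{equation}
We extend it by $F(-a)=F(a)$ and $F(0)=0$.

We use Henriot's uniform version of the Nair--Tenenbaum bound \cite[Corollary 1 and the remark after it]{He} in the following form. Let $Q_1,\dots,Q_l$ be primitive, pairwise non-proportional integer polynomials of degree one, with coefficients $O(N^{O(1)})$. Then
\begin{equation}\label{henriot}
\sum_{|u|\leqslant N}\prod_{i=1}^lF(Q_i(u))\ll N(\log3N)^{l\delta+\eps}.
\end{equation}
Indeed, after a shift of $u$, his bound is $N$ times a product of three factors. The discriminant factor is $O((\log 3N)^\eps)$. The sieve factor is $O((\log3N)^{-l+\eps})$, because $\prod Q_i$ has $l$ roots modulo every prime not dividing its leading coefficient or its discriminant. The third factor is at most $(\sum_{a\ll N}F(a)/a)^l$.

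\begin{prop}\label{upper}
If $f_I=F$ for all $I$, then $\Lambda(f)\ll_F\bX(\log B)^{\delta\sharp E+\eps}$.
\end{prop}

\begin{proof}
Fix $(m,g)\in\Omega$. Put $\lambda_*=1$ if $b_1$ is proportional to $x_1$, and $\lambda_*=\lambda$ otherwise. Let $m_j$ be the content of $x_j$. Let $k\geqslant2$, and let $x_1,\dots,x_{k-1}$ be pairwise independent with $|gx_j|\ll X_j$. We claim that
\begin{equation}\label{step}
\sum_{0<|gx_k|\ll X_k}d(m_k)^{nK}\prod_{j<k}F(a_{jk})\ll X_k^2(\log B)^{(k-1)\delta+\eps}\lambda_*^{-\eps}\prod_{j<k}d(m_j)^K .
\end{equation}
Since $a_{jk}\ll X_k^2$, each term on the left is $O(X_k^\eps)$.

The multiples of $b_1$ contribute only if $b_1$ is not proportional to $x_1$. They then give $O(X_k^{1+\eps}/\lambda)$, which is $O(X_k^2\lambda^{-\eps})$ because $X_k\lambda\gg1$.

Write the other vectors as $x_k=m_k(ub_1+u'b_2)$, with $|u|\leqslant N$ and $0<|u'|\leqslant N'$. Here $N\asymp X_k/(m_k\lambda)$ and $N'\asymp X_k\lambda/m_k$. There are $O(X_k^2/m_k^2)$ of them for each $m_k$, so the range $m_k>X_k^{1/2}$ contributes $O(X_k^2)$.

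Suppose that $m_k\leqslant X_k^{1/2}$, so that $N\gg X_k^{1/2}$. We have $a_{jk}=m_k(c_ju+c_j'u')$, where $\gcd(c_j,c_j')=m_j$ and $c_j,c_j'u'\ll X_k^2$. If $c_j\neq0$, then $c_ju+c_j'u'$ is a polynomial of degree one in $u$, whose content divides $m_j\gcd(c_j,u')$. These polynomials are pairwise non-proportional. At most one $c_j$ vanishes, and then $a_{jk}=\pm m_km_ju'$.

Let $l$ be the number of non-zero $c_j$, and let $D$ be their product. We remove the contents using \eqref{class} and apply \eqref{henriot}. The sum over $u$ is
\[
\ll N(\log B)^{l\delta+\eps}d(m_k)^{2nK}F(u')^{k-1-l}\sum_{c\mid(D,u')}d(c)^{nK}\prod_{j<k}d(m_j)^K .
\]
The exponent $k-1-l$ is $0$ or $1$. By \eqref{class} and \eqref{henriot} again,
\[
\sum_{0<|u'|\leqslant N',\ c\mid u'}F(u')^{k-1-l}\ll d(c)^K\frac{N'}c(\log B)^{(k-1-l)\delta+\eps}.
\]
Also $\sum_{c\mid D}d(c)^{O(1)}/c\ll(\log\log B)^{O(1)}$. As $NN'\asymp X_k^2/m_k^2$, the sum over $m_k$ converges. This proves \eqref{step}.

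Apply \eqref{step} in \eqref{unfold} for $k=n,n-1,\dots,2$. It remains to integrate $d(m)^{nK}\lambda_*^{-n\eps}$ over $\Omega$. This gives $O(X_1^2)$ by the first part of Lemma \ref{skew}.
\end{proof}

\begin{lemma}\label{small}
Let $f_I(a)=(A_I/|a|)^{1/2}$ for $a\neq0$ and $f_I(0)=0$, and let $f_J=1$ for $J\neq I$. Then $\Lambda(f)\ll\bX$.
\end{lemma}

\begin{proof}
Let $I=\{j,k\}$ with $j<k$, and fix $x_j\neq0$ of content $m_j$. Then $a_I$ is a multiple of $m_j$ of size $O(|gx_j|X_k)$. Each value is taken by $O(m_jX_k/|gx_j|)$ vectors $x_k$. So the sum over $x_k$ is $O(X_k^2(X_j/|gx_j|)^{1/2})$.

If $j=1$, we conclude from $\int_\Omega(X_1/my)^{1/2}\ll X_1^2$. If $j\geqslant2$ and $H\gg1$, the number of $x_j\neq0$ with $|gx_j|\leqslant X_j/H$ is $O(X_j^2/H^2+X_j/(H\lambda))=O(X_j^2/H)$. We conclude by summing over dyadic $H$.
\end{proof}

\section{Counting points on the universal torsor}

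\begin{Notations}
Given $v$, we put
\[
T_\rho=e^{\langle D_\rho,v\rangle},\quad X_j=e^{\langle\xi_j,v\rangle},\quad Z=\min_\rho T_\rho,\quad B=\max(16,\max_IA_I).
\]
By Lemma \ref{geom}, $A_I=\prod_{\rho\in R_I}T_\rho$ and $e^{\kappa(v)}=\bX\prod_{\rho\in R_0}T_\rho$. Permuting the columns only permutes the $a_I$ up to sign, so we may assume that the $X_j$ increase. If $v$ is admissible and large, then \eqref{Zrange} holds. We set $s=\max_I\sharp R_I$.

For a non-zero $a\in C(\Z)$, let $\sigma(a)$ be the number of $\SL_2(\Z)$-orbits of integer matrices with $a(M)=a$. Counting their row lattices shows that $\sigma(a)$ is the sum of the divisors of the content of $a$. We have $\sigma=\prod_p\sigma_p$, where $\sigma_p$ is the same count over $\Z_p$. By Lemma \ref{geom}(1), $\sigma_p(a(t))=1$ on $\cT(\Z_p)$.
\end{Notations}

Translating $\Phi$ by an element of $\TNS(\Q)$ changes neither $N_\Phi(v)$ nor $\int\Phi\,d\mu_\cT$. Some cocharacter of $\TNS$ is positive on all the $D_\rho$. So we may assume in Theorem \ref{thmT} that $\Phi$ is supported on points which are integral at every prime. As $a\neq0$ on $\cT$, we can choose $W$ such that $\chi\circ a>0$ on the real projection of this support.

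\subsection{The upper bound}

Hooley's function $\Delta_s(a)$ is the largest number of factorizations $a=t_1\cdots t_s$ into positive integers with $(\log t_1,\dots,\log t_{s-1})$ in a translate of the unit cube. Every factorization of $ab$ is a product of factorizations of $a$ and of $b$, so $\Delta_s(ab)\leqslant d(a)^s\Delta_s(b)$. Hall and Tenenbaum \cite[Chapter 7]{HT} proved that
\[
\sum_{a\leqslant x}\Delta_s(a)\ll_{s,\eps}x(\log3x)^\eps .
\]
By H\"older's inequality between the first and second moments, $F=\Delta_s^{1+\eps}$ satisfies \eqref{class} with $\delta=O_s(\eps)$.

\begin{proof}[Proof of Theorem \ref{thmT}(2)]
Each point counted has non-zero integer coordinates $t_\rho\ll T_\rho$. This gives the last assertion. After translating $v$ and $\Phi$ by a fixed vector we may assume that all $T_\rho\geqslant1$.

If $a_I(t)=a$, then $T_\rho|a|/A_I\ll|t_\rho|\ll T_\rho$ for $\rho\in R_I$. Hence $N_\Phi(v)\ll\Lambda(f)\prod_{R_0}T_\rho$, where $f_I(0)=0$ and
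\[
f_I(a)=\Delta_s(|a|)\log^s(3+A_I/|a|)\qquad(a\neq0).
\]
Apply H\"older's inequality with exponent $1+\eps$ on the product of the $\Delta_s$, and bound that factor by Proposition \ref{upper}. On the support of $\chi$, any fixed power of the product of the logarithms is $O(\sum_I(A_I/|a_I|)^{1/2})$. So Lemma \ref{small} bounds the other factor. Thus $\Lambda(f)\ll\bX(\log B)^{O(\eps)}$.
\end{proof}

\subsection{Points in congruence classes}

Let $w(t)=\prod_\rho w_\rho(t_\rho)$ with fixed $w_\rho\in C_c^\infty(\R)$. Let $\phi(t)=\prod_\rho\phi_\rho(t_\rho)$, where each $\phi_\rho$ has period $\ell$ and is bounded by $1$. We study
\[
N(\phi)=\sum_{t\in Y^\circ(\Q)\cap\Z^R}\sigma(a(t))\,\chi(a(e^{-v}t))\,w(e^{-v}t)\,\phi(t).
\]
The singular series and the singular integral are
\begin{align*}
\fS(\phi)&=\sum_{\gamma\in(\Q/\Z)^E}S(\gamma)\int_{\widehat\Z^R}\phi(t)\ee(-\gamma\cdot a(t))\,dt,\\
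\fS_\infty&=\int_{\R^E}S_\infty(\beta)\int_{\R^R}w(t)\ee(-\beta\cdot a(t))\,dt\,d\beta .
\end{align*}

\begin{prop}\label{count}
Both expressions converge absolutely. There are $\eta,C_0>0$, depending only on $n$ and $R$, such that for large admissible $v$
\[
N(\phi)=e^{\kappa(v)}\bigl(\zeta(2)\fS(\phi)\fS_\infty+O(\ell^{C_0}Z^{-\eta})\bigr).
\]
\end{prop}

\begin{proof}
Each free variable contributes a separate factor, equal to $T_\rho$ times its expected density up to $O(\ell)$. So we may assume that $R_0=\varnothing$. Then $N(\phi)=\Lambda(f)$, where $f_I(0)=0$ and
\[
f_I(a)=\sum_{\prod_{R_I}t_\rho=a}\ \prod_{\rho\in R_I}w_\rho(t_\rho/T_\rho)\phi_\rho(t_\rho)\ll d(a)^s\qquad(a\neq0).
\]

\emph{Step 1: convergence.} The inner integrals in $\fS(\phi)$ and $\fS_\infty$ factor as $\prod_Ic_I(\gamma_I)$ and $\prod_Ic_{I,\infty}(\beta_I)$. Let $\gamma_I$ have order $q$. The mean over one variable of $R_I$ vanishes unless $q$ divides $\ell$ times the product of the others. So $c_I(\gamma_I)\ll\ell q^{-1+\eps}$. Integrating by parts in one variable gives likewise $c_{I,\infty}(\beta_I)\ll(1+|\beta_I|)^{-1+\eps}$.

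By Proposition \ref{major}, the $\gamma$ of order $q$ therefore contribute $O(\ell^{\sharp E}q^{-2+\eps})$ to $\fS(\phi)$. The range $|\beta|>Q$ contributes $O(Q^{-1+\eps})$ to $\fS_\infty$.

\emph{Step 2: the Fourier transform of $f_I$.} For $1\leqslant Q\leqslant Z$, let $\fM_I(Q)$ be the set of $\alpha\in\R/\Z$ within $Q/A_I$ of a rational number of denominator at most $Q$. Write such a point as $\gamma+\beta/A_I$. Replacing sums by integrals in residue classes gives
\begin{equation}\label{fmajor}
\widehat{f_I}(\gamma+\beta/A_I)=A_I\bigl(c_I(\gamma)c_{I,\infty}(\beta)+O(\ell Q^2/Z)\bigr).
\end{equation}
We claim that
\begin{equation}\label{fminor}
\widehat{f_I}(\alpha)\ll\ell^2Z^\eps A_IQ^{-1/2}\qquad(\alpha\notin\fM_I(Q)).
\end{equation}
We may assume that $\ell\leqslant Q$. Choose $\rho\in R_I$, put $T=T_\rho$, and let $a'$ be the product of the other variables. The sum over $t_\rho$ is $O(\ell\min(T,\|\ell\alpha a'\|^{-1}))$, where $\|\cdot\|$ is the distance to $\Z$. If $\sharp R_I=1$ this suffices, since $\|\ell\alpha\|>Q/A_I$.

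Otherwise $Z\leqslant T\leqslant A_I/Z$. By Dirichlet's theorem there is a reduced fraction with $|\alpha-b/q|\leqslant q^{-2}$ and $Q<q\leqslant A_I/Q$. The standard estimate for such sums gives
\[
\sum_{a''\ll\ell A_I/T}\min(T,\|\alpha a''\|^{-1})\ll\Bigl(\frac{\ell A_I}{Tq}+1\Bigr)(T+q\log2q)\ll\frac{\ell A_I\log B}Q .
\]
Each non-zero $a'\ll A_I/T$ occurs $O(d(a')^s)$ times, so \eqref{fminor} follows by Cauchy--Schwarz.

\emph{Step 3: truncation.} We redefine $f_I(a)$ to be zero when $d(a)>Z^\eps$. By Proposition \ref{upper} with $F=d^{\,s+2/\eps}$, this changes $\Lambda(f)$ by $O(\bX/Z)$. It changes $\widehat{f_I}$ by $O(A_I/Z)$, so \eqref{fmajor} and \eqref{fminor} still hold. After renaming $\eps$ we have $\|f_I\|_\infty\ll Z^\eps$.

\emph{Step 4: replacing the weights.} List $E$ as $I_1,\dots,I_k$, with the pairs containing $1$ last. Define $Q_1<\dots<Q_k$ by $Q_k=Z^{1/1000}$ and $Q_{i+1}=Q_i^{49}$. Then $\prod_{i'<i}Q_{i'}^3\leqslant Q_i^{1/16}$.

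For $I=I_i$, let $f_I^\sharp$ be the function whose Fourier transform is the restriction of $\widehat{f_I}$ to $\fM_I(Q_i)$, and put $f_I^\flat=f_I-f_I^\sharp$. The set $\fM_I(Q_i)$ has measure $O(Q_i^3/A_I)$. With Parseval's identity and \eqref{fminor} we get
\begin{gather*}
\|f_I^\sharp\|_\infty\leqslant\|\widehat{f_I^\sharp}\|_1\ll Z^\eps Q_i^3,\qquad\|f_I^\flat\|_\infty\ll Z^\eps Q_i^3,\\
\|f_I^\flat\|_2\ll Z^\eps A_I^{1/2},\qquad\|\widehat{f_I^\flat}\|_\infty\ll\ell^2Z^\eps A_IQ_i^{-1/2}.
\end{gather*}
Replace $f_{I_i}$ by $f_{I_i}^\sharp$ for $i=1,\dots,k$ in turn. If $1\notin I_i$ we use Proposition \ref{uniform}(1). If $I_i=\{1,j\}$, all the other weights involving $j$ have already been replaced, and we use Proposition \ref{uniform}(2). In both cases the error is
\[
\ll\bX\ell^2Z^\eps Q_i^{1/16}\bigl(Q_i^{-1/8}+Q_i^3Z^{-1/12}\bigr)\ll\bX\ell^2Z^\eps Q_1^{-1/16}.
\]

\emph{Step 5: the main term.} We have
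\[
\Lambda(f^\sharp)=\int_{\prod_i\fM_{I_i}(Q_i)}\Theta(\alpha)\prod_I\widehat{f_I}(\alpha_I)\,d\alpha .
\]
The arcs are disjoint, and the domain has measure $O(Q_k^4/\prod A_I)$. On it, $\gamma$ has order at most $Q_k^2$ and $|\beta|\ll Q_k$. Inserting Proposition \ref{major} and \eqref{fmajor} therefore costs $O(\bX\ell Z^\eps Q_k^7Z^{-1/3})$. What remains is $\zeta(2)\bX$ times truncations of $\fS(\phi)$ and $\fS_\infty$. By Step 1, completing them costs $O(\bX\ell^{\sharp E}Q_1^{-1/2})$. Since $Q_1$ is a fixed power of $Z$, the result follows on taking $\eps$ small.
\end{proof}

\subsection{The local densities}

Suppose that $\phi=\prod_p\phi^{(p)}$, where $\phi^{(p)}$ is a product of locally constant functions of the $t_\rho\in\Z_p$. Then $\fS(\phi)=\prod_p\fS_p(\phi^{(p)})$, where $\fS_p$ is the sum over the $\gamma$ of $p$-power order. The integrals below are taken over points with non-zero coordinates.

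\begin{lemma}\label{local}
We have
\[
\fS_\infty=\int_{Y(\R)}(\chi\circ a)\,w\,|\omega|_\infty,\qquad\fS_p(\phi^{(p)})=(1-p^{-2})\int_{Y(\Z_p)}(\sigma_p\circ a)\,\phi^{(p)}\,|\omega|_p .
\]
Moreover $\fS_p(1)=1+O(p^{-2})$, and $\fS_p(\mathbf 1_{p\mid t_\rho,\ p\mid t_{\rho'}})\ll p^{-2}$ for $\rho\neq\rho'$.
\end{lemma}

\begin{proof}
The image of $w\,dt$ under $a$ has a density $\varrho$, which is a product of functions of the single coordinates $a_I$. Each of these has compact support and at worst a singularity of the order of a power of $\log|a_I|$. So each lies in every $L^b$ with $b<\infty$.

On the other hand, each $a_I(M)$ has a bounded density for the measure $W(M)\,dM$, because $1/|x|$ is locally integrable in the plane. Mollify each factor of $\varrho$, apply Fourier inversion, and pass to the limit using H\"older's inequality. We obtain
\[
\fS_\infty=\int W(M)\varrho(a(M))\,dM=\int_{C(\R)}\chi\,\varrho\,|\omega_C|_\infty ,
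\]
which is the first formula. The same argument works over $\Q_p$, with $W$ the indicator function of the integral matrices. As $\SL_2(\Z_p)$ has volume $1-p^{-2}$, the function $\chi$ becomes $(1-p^{-2})\sigma_p$.

In the last two statements, $\gamma=0$ contributes $1$ and $p^{-2}$ respectively. In both cases each variable ranges over a subgroup of $\Z_p$, so $c_I(\gamma_I)\geqslant0$. The sum of the $c_I(\gamma_I)$ over $\gamma_I\in p^{-i}\Z/\Z$ is at most $p^i$ times the measure of $\{p^i\mid a_I(t)\}$, hence at most $(i+1)^s$. So the terms $\gamma\neq0$ contribute $O(\sum_{i\geqslant1}(i+1)^{s\sharp E}p^{-2i})=O(p^{-2})$.
\end{proof}

\subsection{The coprimality conditions}

\begin{lemma}\label{sieve}
Let $z\geqslant2$ be fixed. As $|v|\to\infty$ with $v$ admissible, the terms of $N(1)$ in which two coordinates share a prime factor $p>z$ have total absolute value at most $e^{\kappa(v)}(O(1/z)+o(1))$.
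\end{lemma}

\begin{proof}
We may assume that $w\geqslant0$. Put $L=Z^{\eta'}$ with $\eta'=\min(1/3,\eta/(2C_0+2))$. By Proposition \ref{count} and Lemma \ref{local}, the primes $z<p\leqslant L$ contribute $O(e^{\kappa(v)}(1/z+Z^{-\eta/2}))$. We show that the primes $p>L$ contribute $O(e^{\kappa(v)}Z^\eps L^{-1/4})$.

Suppose first that one of the two coordinates, say $t_\rho$, is free. The other has $O(Z^\eps)$ prime factors, and each $p>L$ divides $O(T_\rho/L)$ non-zero values of $t_\rho$. Proposition \ref{upper} with $F=d^s$ bounds the remaining sum.

Otherwise, we discard the points with some $d(a_I)>Z^\eps$, as in Step 3 above. It is then enough to bound by $O(\bX Z^\eps L^{-1/4})$ the $\chi$-weighted number of orbits $M$, with all minors non-zero, which are of one of two kinds.

In the first kind, $p^2\mid a_I$ for some $p>L$. There are $O(A_I/L)$ such integers $a_I\ll A_I$. We apply Proposition \ref{uniform}, with $f_I$ their indicator function and with smooth cutoffs as the other weights.

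In the second kind, some $p>L$ divides $a_I$ and $a_J$, with $I\neq J$. Some index $k\neq1$ lies in exactly one of $I$ and $J$, say $I=\{j,k\}$. In \eqref{unfold} we discard the pairs with $\lambda<L/X_2$, at a cost $O(\bX/L)$. For indices other than $1$, the boxes \eqref{box} then have both sides $\gg L$. The vectors $x_j$ of content greater than $L$ also cost $O(\bX/L)$. This follows from $\sum_{m>L}m^{-2}\ll1/L$, together with the lower bound on the sides if $j\neq1$.

Now fix all vectors except $x_k$. There are $O(\log B)$ primes $p>L$ dividing $a_J$. For each of them, $p\mid\det(x_j,x_k)$ is a non-trivial linear congruence in $x_k$. It holds on a proportion $O(1/L)$ of the box, which finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmT}(1)]
There is a finite set $\mathcal S$ of primes such that $\Phi$ is supported in
\[
\mathcal Y=Y(\R)\times\prod_{p\in\mathcal S}Y(\Z_p)\times\prod_{p\notin\mathcal S}\cT(\Z_p).
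\]
The function $\Phi/((\chi\sigma)\circ a)$, extended by zero, is continuous with compact support on $\mathcal Y$. By the Stone--Weierstrass theorem it is a uniform limit of linear combinations of functions $w\phi$. Here $\phi$ is the indicator function of a residue class, and $w$ is supported in a fixed box. The errors are dominated by small multiples of one non-negative $w$. So it is enough to prove the formula for $\Phi=((\chi\sigma)\circ a)\,w\phi\mathbf 1_{\mathcal Y}$.

For such $\Phi$, the sum $N_\Phi(v)$ is the part of $N(\phi)$ where $t\in\cT(\Z_p)$ for all $p\notin\mathcal S$. Let $z$ be large, and impose this condition only for $p\leqslant z$. This selects finitely many residue classes. By Proposition \ref{count} and Lemma \ref{local}, the resulting sum is
\[
e^{\kappa(v)}\Bigl(\int\Phi\,d\mu_\cT+O(1/z)+o(1)\Bigr),
\]
the factor $\zeta(2)$ being cancelled by $\prod_p(1-p^{-2})$. By Lemma \ref{geom}(1), if $t\notin\cT(\Z_p)$ then $p$ divides two coordinates of $t$. We apply Lemma \ref{sieve}, and let first $|v|$ and then $z$ tend to infinity.
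\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thmA}]
The first statement follows from Lemma \ref{descent} and Theorem \ref{thmT}(1). If $u$ is interior to $C_{\mathrm{eff}}^\vee$, then all $\langle D_\rho,u\rangle$ are positive, so $\log(B)u$ is admissible for large $B$. The second statement follows by taking $\varphi=1$ and approximating the indicator function of $\mathrm D$ from above and below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\varphi\geqslant0$ be continuous on $V(\Ad)$. Let $\mathcal N(B)$ be the sum of $\varphi(P)$ over the points of $U(\Q)$ of anticanonical height at most $B$. Choose $\psi\geqslant0$ with $\int\psi\,dv=1$, supported where $|\kappa|\leqslant\delta$, and take $\Phi$ from Lemma \ref{descent}. Then
\[
\mathcal N(e^{-\delta}B)\leqslant\int_{\kappa(v)\leqslant\log B}N_\Phi(v)\,dv\leqslant\mathcal N(e^\delta B).
\]
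The integrand vanishes unless all $\langle D_\rho,v\rangle\geqslant-O(1)$. By Lemma \ref{geom}(3), $\kappa$ is a combination of all these forms with positive coefficients. So $|v|\ll\log B$ on the relevant domain.

The part of this domain where some $\langle D_\rho,v\rangle\leqslant(\log B)^{2/3}$ has $\nu$-measure $O(B(\log B)^{r-4/3})$. Indeed, if $D_\rho$ is proportional to $\omega_V^{-1}$ its measure is $B^{o(1)}$. Otherwise we take $\kappa$ and $\langle D_\rho,\cdot\rangle$ as two of the coordinates. By Theorem \ref{thmT}(2), this part contributes $o(B(\log B)^{r-1})$.

On the rest of the domain $v$ is admissible and large, so Theorem \ref{thmT}(1) applies uniformly. By homogeneity,
\[
\nu\{v\in C_{\mathrm{eff}}^\vee\mid\kappa(v)\leqslant\log B\}\sim\alpha(V)B(\log B)^{r-1}.
\]
Since $\int\psi\,d\nu=1+O(\delta)$, letting $\delta\to0$ gives
\[
\mathcal N(B)=\Bigl(\alpha(V)\int\varphi\,d\mu_V+o(1)\Bigr)B(\log B)^{r-1}.
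\]
This proves both the asymptotic formula and the equidistribution.
\end{proof}

\end{document}
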